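\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

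\title[Stable irrationality of the instanton component]{Stable irrationality of the instanton component of the moduli space of rank 2 vector bundles on $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the rationality problem for the instanton component $I_n$ of the moduli space of stable rank 2 vector bundles on $\PP^3$ with $c_1=0$ and $c_2=n$, in characteristic zero. We prove that, for all sufficiently large $n$, the variety $I_n$ is not retract rational. In particular, it is neither rational nor stably rational. Moreover, every dominant rational map $\PP^{8n-3}\dashrightarrow I_n$ has even degree. The same statements hold for the corresponding variety of solutions of the complex ADHM equations. The proof uses reduction modulo 2, where the deformations of an instanton are governed by Frobenius pullbacks. It requires no resolution of the singularities of a compactification of $I_n$.
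\end{abstract}

\maketitle

\section{Introduction}

Let $M(0,n)$ denote the Gieseker--Maruyama moduli space of stable rank 2 bundles on $\PP^3$ with $c_1=0$, $c_2=n$. Such a bundle $E$ is a mathematical instanton if $H^1(E(-2))=0$. The simplest instantons are the 't~Hooft bundles, obtained by the Serre construction from $n+1$ skew lines. They are smooth points of an irreducible component $I_n$ of dimension $8n-3$ \cite{H}, the \emph{instanton component}. We take this as the definition of $I_n$, so that the results of \cite{T1}, \cite{T2}, \cite{JV} on the whole instanton locus will not be needed.

The variety $I_n$ is rational for $n\le2$ \cite{H}, for $n=3$ \cite{ES} and for $n=5$ \cite{Ka}. D.~Markushevich and A.~S.~Tikhomirov \cite{MT2} proved its unirationality for $n\le7$. A.~A.~Kytmanov, A.~S.~Tikhomirov and S.~A.~Tikhomirov \cite{KTT} showed that the Ein components of $M(0,n)$ are always stably rational and often rational, and they singled out the rationality of $I_n$ as an open question. Rationality for all $n$ has been asserted in the preprints \cite{MT1} and \cite{HT}.

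In this paper we answer the question in the negative: \emph{$I_n$ is not stably rational for any sufficiently large $n$} (Theorem \ref{main}). In particular, those two assertions cannot hold.

We use the idea, due to J.~Koll\'ar \cite{Ko1} and applied to stable rationality by B.~Totaro \cite{To}, of specializing to a variety in characteristic $p$ which is not separably uniruled. Here $p=2$, and the variety is the quotient of $I_n$ by $PGL_4$. Two known facts make this possible. A.~P.~Rao \cite{R} proved that instantons in characteristic 2 are unobstructed, by relating $S^2E$ to the Frobenius pullback of $E$. L.~Costa and G.~Ottaviani \cite{CO} proved that the nondegeneracy of an instanton monad is detected by a single determinant. The difficulty lies in the degenerations of instantons, for which no classification is available. Our main tool, Theorem \ref{local}, is an inequality valid for an arbitrary degeneration.

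The paper is organized as follows. In Section \ref{s2} we describe instantons by hypermatrices and derive the two facts above in the form we need. In Section \ref{s3} we show that retract rationality of $I_n$ would produce a certain rational curve in characteristic 2. Section \ref{s4} contains the plan of the proof that no such curve exists. Its four steps are carried out in Sections \ref{s5}--\ref{s8}, and the main theorem follows in Section \ref{s9}.

\vspace{2mm}\noindent\textbf{Conventions and notation.}
\begin{itemize}
\item $I_n$ is taken over an algebraically closed field of characteristic 0, and $k=\overline{\mathbb F}_2$.
\item The integer $n$ is assumed sufficiently large, and $m=n-6$. The letter $C$ denotes positive absolute constants, not always the same.
\item Let $R$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$. For lattices $\cL,\cL'$ in a $K$-space, $\ex(\cL,\cL')$ is the length of $\cL/(\cL\cap\cL')$, and
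\[
[\cL:\cL']=\ex(\cL,\cL')-\ex(\cL',\cL),\qquad
\dist(\cL,\cL')=\ex(\cL,\cL')+\ex(\cL',\cL).
\]
Passing to the graded pieces of a flag preserves the total index and does not increase the total distance. The vectors of $\cL\setminus t\cL$ are called primitive.
\item For a $K$-valued bilinear form $\beta$ on two free $R$-modules, $\rho_a(\beta)$ is the number of its elementary divisors of valuation at most $a$. Restricting both arguments to direct summands of corank $c$ lowers $\rho_a$ by at most $2c$. We set $\pol(\beta)=\sum_{a<0}\rho_a(\beta)$. This is the length of the image of the first module in the $K/R$-dual of the second. Neither $\rho_a$ nor $\pol$ increases under pullback.
\end{itemize}

\section{Instanton hypermatrices and their discriminant}\label{s2}

Fix free $\mathbb Z$-modules $H,U,W$ of ranks $n,4,2n+2$; we keep the same letters after base change. Points of $\PP^3$ are lines in $U$. Put $V=U^\vee$ and $\Lambda=\wedge^2V$. The module $\Lambda$ carries the quadratic form $\Pf$, with polar form $\langle\ ,\ \rangle$. On $W$ we have coordinates $\lambda_i$ and the forms
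\[
\omega=\sum\lambda_{2i-1}\wedge\lambda_{2i},\qquad q=\sum\lambda_{2i-1}\lambda_{2i}.
\]

A \emph{monad datum} is a linear map $\alpha:H\otimes U\to W$ satisfying identically the ADHM equations
\begin{equation}\label{adhm}
\omega(\alpha(\xi,p),\alpha(\xi',p))=0.
\end{equation}
It defines a complex $H\otimes\cO(-1)\xrightarrow{a}W\otimes\cO\xrightarrow{b}H^\vee\otimes\cO(1)$. We say that $\alpha$ \emph{degenerates} at a geometric point $p$ if $\alpha(\xi,p)=0$ for some $\xi\ne0$. If it degenerates nowhere, the cohomology $E$ of the complex is a rank 2 bundle.

A \emph{hypermatrix} is a symmetric bilinear map $A:H\times H\to\Lambda$. It defines an alternating form $\widetilde A$ on $H\otimes U$. Each monad datum gives a hypermatrix by $\widetilde A=\alpha^*\omega$.

In $\Gamma^2H=(S^2H^\vee)^\vee$ write $\xi^{[2]}=\xi\otimes\xi$ and $\xi y=\xi\otimes y+y\otimes\xi$. Define a symmetric bilinear form $B$ on $\Gamma^2H$, and the \emph{discriminant} $D$ of $A$, by
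\[
B(\xi^{[2]},\xi'^{[2]})=\Pf A(\xi,\xi'),\qquad D=\det B.
\]
Polarization gives
\begin{equation}\label{B}
B(\xi y,\xi'y')=\langle A(\xi,\xi'),A(y,y')\rangle+\langle A(\xi,y'),A(y,\xi')\rangle.
\end{equation}

\begin{lemma}\label{small}
Let $\alpha$ be a monad datum over a field, where for this lemma $H\ne0$ and the symplectic space $W$ have arbitrary dimensions.

(i) If $D\ne0$, then $\alpha$ degenerates nowhere.

(ii) If $\dim W\le2\dim H$, then $\alpha$ degenerates at infinitely many points.
\end{lemma}

\begin{proof}
If $\alpha(\xi,p)=0$, then $p$ is in the kernel of every $A(\xi,\xi')$, so $\xi^{[2]}\in\ker B$. If (ii) failed, the complex would be a monad on some plane. Its cohomology would have rank 0 and $c_2=\dim H\ne0$, which is impossible.
\end{proof}

\begin{theorem}\label{disc}
Let $\alpha$ be a monad datum in characteristic 2 which degenerates nowhere. Then $D\ne0$, and the map
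\begin{equation}\label{dPhi}
\mathrm{Hom}(H\otimes U,W)\to S^2H^\vee\otimes S^2V,\qquad
\dot\alpha\mapsto\omega(\alpha(\xi,p),\dot\alpha(\xi,p)),
\end{equation}
is surjective.
\end{theorem}

\begin{proof}
Consider the linear complex $L$ with terms $L^i\otimes\cO(i)$, $-2\le i\le2$, where the spaces $L^i$ are
\[
\Gamma^2H,\quad H\otimes W,\quad \wedge^2W\oplus(H\otimes H^\vee),\quad W\otimes H^\vee,\quad S^2H^\vee,
\]
and the differential is
\begin{gather*}
\xi^{[2]}\mapsto\xi\otimes a\xi,\qquad
\xi\otimes w\mapsto a\xi\wedge w+\xi\otimes bw,\\
w\wedge w'\mapsto w\otimes bw'+w'\otimes bw,\qquad
\xi\otimes e\mapsto a\xi\otimes e,\qquad w\otimes e\mapsto bw\cdot e.
\end{gather*}
At a point $p$, split $W=H\oplus E_p\oplus H^\vee$. The fibre of $L$ becomes the direct sum of $\wedge^2E_p$, of tensor products with an acyclic factor, and of the exact sequences
\[
\Gamma^2H\to H\otimes H\to\wedge^2H,\qquad
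\wedge^2H^\vee\to H^\vee\otimes H^\vee\to S^2H^\vee.
\]
Hence the only cohomology sheaf of $L$ is $\wedge^2E=\cO$. Thus $L(-1)$ and $L(-2)$ have no hypercohomology.

For $L(-1)$ this says that $W\otimes H^\vee\to S^2H^\vee\otimes V$ is bijective. Multiplying by $V$, we obtain the surjectivity of \eqref{dPhi}.

For $L(-2)$ it says that the differential
$H^3(\Gamma^2H\otimes\cO(-4))\to S^2H^\vee$
of the hypercohomology spectral sequence is bijective. Let $\partial_i,a_i,b_i$ be the values of the differential of $L$ and of $a,b$ at the basis vectors of $U$. Products of the $\partial_i$ define a morphism to $L$ from the Koszul complex with terms $\wedge^{i+2}U\otimes\Gamma^2H\otimes\cO(i)$. By naturality, the above differential is $\partial_4\partial_3\partial_2\partial_1$ up to a nonzero scalar. With $A_{ij}=b_ia_j$, this operator sends $\xi^{[2]}$ to
\[
A_{42}\xi\cdot A_{31}\xi+A_{41}\xi\cdot A_{32}\xi+A_{43}\xi\cdot A_{21}\xi=\Pf A(\xi,\cdot).
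\]
So $B$ is nondegenerate.
\end{proof}

Let $\cA$ be the subscheme of the projective space of hypermatrices over $\mathbb Z$ on which $D\ne0$ and the Pfaffians of order $2n+4$ of $\widetilde A$ vanish. It is affine. Lemma \ref{small}, applied to $(H\otimes U)/\ker\widetilde A$, shows that $\widetilde A$ has rank exactly $2n+2$ on $\cA$. Consequently, monad data with $D\ne0$ are surjective, and their scheme $\cY$ is a $GSp(W)$-torsor over $\cA$.

In characteristic 2, the left side of \eqref{adhm} is the polarization in $\xi$ of
\[
\Phi=q\circ\alpha\in S^2H^\vee\otimes S^2V.
\]
The differential of $\Phi$ is \eqref{dPhi}. Hence the equations \eqref{adhm} have independent differentials, and \emph{$\cY$ and $\cA$ are smooth over $\mathbb Z$ at all points of characteristic 2}; cf.~\cite{R}.

The group $PGL(H)$ acts on $\cA$ with trivial scheme-theoretic stabilizers. Indeed, surjectivity of $\alpha$ gives $H^0(E)=0$, so $E$ is stable and therefore simple. An element of a stabilizer, over a local Artin ring, induces an automorphism of $E$, and is recovered from its action on $H^2(E(-3))=H$. In characteristic 0 the quotient $\cA/PGL(H)$ is an open subset of the instanton moduli space, by the monad description of instantons \cite{BH}. We denote by $\widetilde I_n$ the component of the characteristic 0 fibre of $\cY$ lying over $I_n$.

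\section{The quotient $\cZ$ and reduction modulo 2}\label{s3}

Let $O$ be the ring of Witt vectors of $k$, and let $G=PGL(H)\times PGL(U)$. We use the following results of geometric invariant theory over $O$ \cite{S}, \cite[Prop.~0.9]{MFK}. The points of $\cA_O$ with closed geometric orbit and finite stabilizer form an open set. The action on it is proper, and its quotient is open in $\Spec\cO(\cA_O)^G$. On the open subset where the stabilizers are trivial, the quotient map is a torsor.

We shall also use an elementary observation in characteristic 2:
\begin{equation}\label{scalar}
\text{if }\theta\in\mathfrak{gl}(V)\text{ acts on }\Lambda\text{ as a scalar, then }\theta\text{ is a scalar and acts by }0.
\end{equation}
Indeed, $\theta$ must be diagonal, with all sums $\theta_{ii}+\theta_{jj}$, $i\ne j$, equal.

\begin{theorem}\label{quot}
There are an invariant open subset $\cA^\circ\subset\cA_O$ and a $G$-torsor $\cA^\circ\to\cZ$ with the following properties. The scheme $\cZ$ is an affine open subset of $\Spec\cO(\cA_O)^G$, smooth over $O$ with nonempty geometrically irreducible fibres. The generic fibre of $\cX=\cA^\circ/PGL(H)$ is a dense open subset of $I_n$.
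\end{theorem}

\begin{proof}
Take decomposable forms $L_0,\dots,L_n\in\Lambda$ representing skew lines, and write $H=\{(x_0,\dots,x_n):\sum x_i=0\}$. The associated 't~Hooft hypermatrix is $A(x,y)=\sum x_iy_iL_i$. It comes from the evident map to $W=\bigoplus U/\ker L_i$, which degenerates nowhere because a point lies on at most one of the lines. We claim that over $k$ a general such $A$ has closed orbit and trivial stabilizer.

The form $\det A=\sum_i\prod_{j\ne i}L_j\in S^n\Lambda$ specializes to $L_1\cdots L_n$. Consider a nontrivial one-parameter subgroup of $SL(U)$, and let $w>0$ be its highest weight on $\Lambda$. Each $L_i$ has highest weight at least $-w$, and exactly $w$ unless its line meets a certain fixed line. Five general lines have no common transversal. So the product has highest weight at least $(n-8)w>0$, and it is stable.

The stabilizer of $[L_1\cdots L_n]$ in $PGL(U)$ is trivial. An infinitesimal symmetry has every $L_i$ as an eigenvector, and so vanishes by \eqref{scalar}. The configurations of $n$ lines permuted by some $g\ne1$ form a set of dimension at most $3n+15<4n$. By openness, $\det A$ is also stable with trivial stabilizer.

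Now lift $A$ to the locus $D=1$ in the cone over $\cA_k$, which is finite over $\cA_k$. Every $A'$ in the closure of its $SL(H)\times SL(U)$-orbit has $\det A'$ in the closed orbit of $\det A$. So the stabilizer of $[A']$ in $G$ lies in $PGL(H)$, and is trivial. All orbits in the closure therefore have the same dimension, which proves the claim.

The hypermatrix $A$ lifts to a 't~Hooft hypermatrix over $O$, along which $\cA_O$ is smooth. It remains to take a small irreducible affine neighbourhood $\cZ$ of its image in the quotient.
\end{proof}

Recall that a variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Stably rational varieties are retract rational.

Let $\kappa$ be a finitely generated extension of $k$. We let $\Der_k\kappa$ act on $\kappa(T)$ by $\delta T=0$. Call a point $z\in\cZ(\kappa(T))$ \emph{movable} if it lifts to $\cX(\kappa(T))$ and the vectors $\delta z$, $\delta\in\Der_k\kappa$, span the tangent space of $\cZ_k$ at $z$.

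\begin{theorem}\label{spec}
Let $X$ be $I_n$ or $\widetilde I_n$. Suppose that $X$ is retract rational, or is dominated by a projective space through a generically finite rational map of odd degree. Then, for some $\kappa$, there is a movable point $z\notin\cZ(\kappa)$.
\end{theorem}

\begin{proof}
This is a version of the specialization of $R$-equivalence; cf.~\cite{Ko2}. By spreading out, the hypothesis holds over $\overline{\mathbb Q}$, and hence over a finite extension $k_0$ of the fraction field of $O$. The generic point of the special fibre of $\cX$, or of its preimage in $\cY$, defines a discrete valuation of $k_0(X)$.

In the retract rational case put $F=k_0(X)$. In the other case let $F$ be the function field of the projective space, and choose an extension of the valuation with odd residue degree. In both cases the residue field $\kappa$ is separable over $k(\cZ_k)$. The image of a straight line is a rational map $\PP^1_F\dashrightarrow\cX_F$ which sends $0$ to the tautological point and $\infty$ to a $k_0$-point.

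Embed $\cZ$ in a projective space over $O$, and write the induced curve as $[\sum\mathbf a_iT^i]$ with vector coefficients $\mathbf a_i$. Consider an edge of the Newton polygon of this polynomial. Adjoin a root of a uniformizer, which leaves $\kappa$ unchanged, and rescale $T$ and the polynomial to put the edge on the horizontal axis. Reduction gives a map from $\PP^1_\kappa$ to the closure of $\cZ_k$. Its values at $0$ and $\infty$ are the reductions of the points $[\mathbf a_i]$ at the ends of the edge.

The first vertex gives the tautological point $z_0\in\cZ(\kappa)$, and the last gives a $k$-point. So some edge gives a nonconstant map. Let $z$ be the first such map. Then $z(0)=z_0$. By separability, the vectors $\delta z$ span the tangent space at $T=0$, and hence generically.

Finally, $z$ is the reduction of a point of $\cZ$ over the ring of the Gauss valuation. The pullback of the $PGL_4$-torsor $\cX\to\cZ$ to this discrete valuation ring is generically trivial, hence trivial. So $z$ lifts to $\cX$.
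\end{proof}

\section{Plan of the proof of the main result}\label{s4}

It remains to show that a movable point $z$ is constant. Since $\cA$ is affine, it is enough to show that $z$ has potentially good reduction at every place of $\kappa(T)/\kappa$.

\vspace{1mm}\textbf{Step 1} (Section \ref{s5}). We attach to $z$ two Jacobians $J_1,J_2$ such that
\begin{equation}\label{j}
j_1=J_1^{n+1}/D^6,\qquad j_2=J_2^{n+1}/D^{10}
\end{equation}
are nonzero elements of $\kappa(T)$. The Jacobian $J_2$ vanishes at each place of bad reduction. If all zeros of $D$ were simple, the product formula for $j_2$ would finish the proof for $n\ge10$. The role of $J_1$ is to control zeros of high order.

\vspace{1mm}\textbf{Step 2} (Section \ref{s6}). We prove an inequality for lattices in a tensor product, and describe the lattices for which it is nearly an equality.

\vspace{1mm}\textbf{Step 3} (Section \ref{s7}). We differentiate the diagonal of the form $B$ twice and apply Step 2. This produces an integral model in which the order of $D$ is bounded in terms of the order of $J_1$, with a ratio strictly better than the one in \eqref{j}.

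\vspace{1mm}\textbf{Step 4} (Section \ref{s8}). We deduce that a fixed combination of the orders of $j_1$ and $j_2$ is nonnegative at every place, and positive at the bad ones. For even $n$ the moduli space is not fine \cite{HN}, so this step also has to treat a Brauer class.

\section{Two Jacobians. Models over a valuation ring}\label{s5}

From now on all fields have characteristic 2. For a $K$-space $X$, let $\widehat X$ be its Frobenius pullback, so that $\widehat{cx}=c^2\hat x$. A derivation $\delta$ of $K$ acts on $\widehat X$ by $\nabla_\delta(c\hat x)=\delta(c)\hat x$. It acts likewise on the associated tensor spaces.

Let $\alpha\in\cY(K)$ have hypermatrix $A$, and put $P=\widehat H^\vee$. By \eqref{adhm}, $\Phi$ is additive in $\xi$, so $\Phi\in P\otimes S^2V$. Its polarization in $p$ is the diagonal of $A$:
\[
\eta\in P\otimes\Lambda,\qquad \eta(\hat\xi)=A(\xi,\xi).
\]
Use a basis of $V$ to define $\nabla_\delta\Phi$ and $\nabla_\delta\eta$. Fix a basis $\theta_1,\dots,\theta_{15}$ of $\mathfrak{gl}_4(\mathbb F_2)$ modulo scalars. For tuples of derivations define determinants of sizes $6n$ and $10n$:
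\begin{align*}
J_1&=\det\bigl(\eta,\ (\theta_i\eta)_i,\ \nabla_{\delta_1}\eta,\dots,\nabla_{\delta_{6n-16}}\eta\bigr),\\
J_2&=\det\bigl(((\lambda_i\alpha)^2)_i,\ \Phi,\ (\theta_i\Phi)_i,\ \nabla_{\delta_1}\Phi,\dots,\nabla_{\delta_{8n-18}}\Phi\bigr).
\end{align*}
Call a set of derivations \emph{versal} for $A$ if the vectors $\delta\alpha$, together with the action of $\mathfrak{gl}(H)\oplus\mathfrak{gl}(U)\oplus\mathfrak{gsp}(W)$, span $T_\alpha\cY_K$. Let $P_\eta\subset P$ be the span of the six coordinates of $\eta$.

\begin{lemma}\label{jac}
(i) For given derivations, the expressions \eqref{j} depend only on the $G(K)$-orbit of $[A]\in\cA(K)$.

(ii) For a versal set of derivations, $\dim P_\eta=6$, and neither $J_1$ nor $J_2$ vanishes identically.
\end{lemma}

\begin{proof}
(i) A symplectic change of basis in $W$ changes $\Phi$ by a combination of the $(\lambda_i\alpha)^2$. These vectors are killed by the $\nabla_\delta$ and the $\theta_i$, and are transformed with determinant 1. So $J_2$ is unchanged.

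A change of basis in $H$ of determinant $c$ multiplies $(J_1,J_2,D)$ by $(c^{12},c^{20},c^{2n+2})$. For a change in $U$ the factors are $(c^{3n},c^{5n},c^{n(n+1)/2})$, since the extra terms in the derivatives are combinations of the $\theta_i$ columns. Finally, multiplying the $\lambda_{2i}\alpha$ by $c$ replaces $A$ by $cA$ and gives the factors $(c^{6n},c^{10n},c^{n(n+1)})$.

(ii) The map \eqref{dPhi} sends $T_\alpha\cY_K$ onto $P\otimes S^2V$. It sends $\delta\alpha$ to $\nabla_\delta\Phi$ and kills $\mathfrak{gl}(H)$. It sends $\mathfrak{gsp}(W)$ into the span of $\Phi$ and the $(\lambda_i\alpha)^2$. So the possible columns of $J_2$ span $P\otimes S^2V$, and those of $J_1$ span $P\otimes\Lambda$.

If $\langle\eta,\ell\rangle=0$ for some $\ell\ne0$, then $\langle f,\ell\rangle\in P_\eta$ for every possible column $f$ of $J_1$. This is impossible since $n>6$. Thus $\dim P_\eta=6$, and $\eta$ and the $\theta_i\eta$ are independent by \eqref{scalar}. The $(\lambda_i\alpha)^2$ are independent because $\alpha$ is surjective, and their polarizations vanish. The assertion follows.
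\end{proof}

Until the end of Section \ref{s7}, $K$ has a normalized discrete valuation $v$, whose ring $R$ is finite over its subring of squares $R^2$. A derivation is \emph{logarithmic} if $v(\delta c)\ge v(c)$ for all $c\in K$. We fix a finitely generated $R$-module $\cD$ of logarithmic derivations which is versal for $A$.

A lattice in $\widehat X$ is \emph{horizontal} if it has a basis $c_i\hat x_i$ with $x_i\in X$ and $c_i\in K^*$. We can always take $c_i\in\{1,t\}$. Such a lattice and its dual are preserved by $\nabla_\delta$ for $\delta\in\cD$.

\begin{lemma}\label{max}
Let $\beta:X\times X\to Y$ be symmetric bilinear with zero kernel, and let $\cE\subset Y$ be a lattice. Every horizontal lattice on which $\hat\beta$ takes values in $\widehat\cE$ is contained in another such lattice on which $\hat\beta$ has zero kernel modulo $t$.
\end{lemma}

\begin{proof}
These lattices are bounded, so we may take a maximal one. The coordinates of $\hat\beta(c_i\hat x_i,c_j\hat x_j)$ lie in $c_ic_jK^2$. Hence the reduction of $\hat\beta$ has two diagonal blocks, corresponding to $c_i=1$ and $c_i=t$, and each block is a Frobenius pullback.

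If there is a kernel, it therefore contains the reduction of a primitive vector $c\hat x$ from one block. We can take this vector as a basis vector. The coordinates of $\hat\beta(c\hat x,c\hat x)$ are squares divisible by $t$, hence by $t^2$. So we can divide $c\hat x$ by $t$, contrary to maximality.
\end{proof}

A \emph{weak model} of $A$ is a triple $(Q,\cE,\cH)$ consisting of
\begin{itemize}
\item a nonzero multiple $Q$ of $\Pf$;
\item a lattice $\cE\subset\Lambda$, self-dual for the polar form of $Q$;
\item a horizontal lattice $\cH\subset\widehat H$ with $\widehat A(\cH,\cH)\subset\widehat\cE$.
\end{itemize}
We then form $\langle\ ,\ \rangle$ and $B$ using $Q$, put $\cP=\cH^\vee$, and define $d$ by
\[
2d=v(\det\widehat B|_{\Gamma^2\cH}).
\]
Evaluation on a basis $c_i\hat\xi_i$ of $\cH$ shows that $\eta\in\cP\otimes\cE$. The weak model is \emph{maximal} if $\widehat A$ has zero kernel modulo $t$. By Lemma \ref{max} this can be achieved by enlarging $\cH$.

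A weak model is a \emph{model} if $\cE$ has a hyperbolic basis for $Q$. Up to order and a common scalar, a hyperbolic basis consists of the exterior products of a basis of $V$. So, after rescaling $A$ and changing the basis of $V$, we may assume that $Q=\Pf$ and $\cE=\wedge^2R^4$. Computing in the basis $\xi_i$, and putting $\nu=\sum v(c_i)$, we have $d=v(D)+(n+1)\nu$. Set
\[
v_\cH(J_1)=v(J_1)+6\nu,\qquad v_\cH(J_2)=v(J_2)+10\nu,\qquad g_i=\min_{\cD}v_\cH(J_i),
\]
where the minima are over tuples from $\cD$. Thus $v_\cH(J_i)$ is the order of the determinant in a basis of $\cP$. The model is \emph{mixed} if both $1$ and $t$ occur among the $c_i$.

\begin{lemma}\label{gain}
For every model, $d,g_1,g_2\ge0$. Moreover:

(i) If the model is mixed, then $d>0$ and $g_2\ge2$.

(ii) If it is not mixed, then $v_\cH(J_i)\ge0$ for all derivations preserving $R$, logarithmic or not. If also $d>0$, then $v_\cH(J_2)\ge1$ for all such derivations.
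\end{lemma}

\begin{proof}
Work over the $\mathbb Z/2$-graded ring $R[\sqrt t]$, with the basis $\sqrt{c_i}\,\xi_i$ of $H$. The image of $\alpha$ is a graded lattice on which $\omega$ is integral. Symplectic Gram--Schmidt orthogonalization, followed by rescaling, embeds it in a lattice with a homogeneous symplectic basis. Each pair in this basis has the form $(w,w')$ or $(t^{1/2}w,t^{-1/2}w')$, with $w,w'$ defined over $K$. The powers of $t$ affect neither $q$ nor $J_2$.

In these bases $\alpha$ is integral. So is $\delta\alpha$ for logarithmic $\delta$, where we differentiate the entries in the $K$-bases. Hence all columns of $J_1,J_2$ are integral. Since $\nabla_\delta\Phi=\omega(\alpha,\delta\alpha)$, the reductions of all columns of $J_2$ vanish at each pair $(\xi,p)$ at which the reduction of $\alpha$ vanishes. Such a pair exists if $d>0$, by Theorem \ref{disc}.

If the model is not mixed, rescale $A$ so that all $c_i=1$. The argument then applies to all derivations preserving $R$, which proves (ii).

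If it is mixed, the reduction of $\alpha$ is an orthogonal sum of two monad data with nonzero spaces $H',H''$. The even numbers $\dim W'-2\dim H'$ and $\dim W''-2\dim H''$ add up to 2, so one is nonpositive. By Lemma \ref{small}, $d>0$ and there are degenerate pairs with distinct points $p$. They give independent linear forms on the reduction of $\cP\otimes S^2V$. Hence $g_2\ge2$.
\end{proof}

\section{Lattices in a tensor product}\label{s6}

Let $\bar P$ be a $K$-space of dimension $m$. Fix a nonzero multiple $\langle\ ,\ \rangle$ of the polar form on $\Lambda$; it is symplectic. Define a product on $\bar P\otimes\Lambda$ by
\[
(p\otimes\ell)(p'\otimes\ell')=\langle\ell,\ell'\rangle pp'\in S^2\bar P.
\]
For a lattice $\cN\subset\bar P\otimes\Lambda$, let $\cN^2$ be the lattice generated by products, and put $\cN(\ell)=\langle\cN,\ell\rangle\subset\bar P$. Given a lattice $\cP'\subset\bar P$ and a self-dual lattice $\cE\subset\Lambda$, set
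\begin{equation}\label{sigma0}
\sigma_0=[\cP'\otimes\cE:\cN]-\frac6{m+1}[S^2\cP':\cN^2].
\end{equation}
This number is independent of $\cP'$, of $\cE$ and of the scaling of the form.

\begin{theorem}\label{lattice}
We have $\sigma_0\ge0$. After a suitable rescaling of the form, there are a self-dual lattice $\cE$ and a lattice $\cP_0\subset\bar P$ such that
\begin{gather}
\dist(\cN^2,S^2\cP_0)\le Cm\sigma_0,\qquad [\cP_0\otimes\cE:\cN]\le C\sigma_0,\label{L1}\\
\ex(\cP_0,\cN(\ell))\le C\sigma_0\quad\text{for all primitive }\ell\in\cE.\label{L2}
\end{gather}
\end{theorem}

\begin{proof}
Suppose two lattices $\cP',\cP''$ have bases $p_i$ and $t^{c_i}p_i$. Then $\cP'\cP''$ has the basis $t^{\min(c_i,c_j)}p_ip_j$, $i\le j$. With $\vartheta=\sum_{i<j}|c_i-c_j|$, this gives
\begin{equation}\label{prod}
[S^2\cP':\cP'\cP'']=\tfrac{m+1}2[\cP':\cP'']-\tfrac12\vartheta.
\end{equation}
Some $c$ among the $c_j$ satisfies $\sum|c_i-c|\le2\vartheta/m$. For this $c$ we have $\dist(\cP'\cP'',t^cS^2\cP')\le4\vartheta$.

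Extend any $\ell=\ell_1\ne0$ to a basis of $\Lambda$ with $\langle\ell_i,\ell_j\rangle=\delta_{i+j,7}$. Let $\cP_i$ consist of the coefficients of $\ell_i$ in $\cN\cap\sum_{j\le i}\bar P\ell_j$. Then $\cP_6=\cN(\ell)$ and $\cP_i\cP_{7-i}\subset\cN^2$. Applying \eqref{prod} to these three pairs, we obtain
\[
\sum_{i=1}^3\Bigl([\cN^2:\cP_i\cP_{7-i}]+\tfrac12\vartheta_i\Bigr)=\tfrac{m+1}2\sigma_0.
\]
So $\sigma_0\ge0$, and for every $\ell\ne0$ the lattice $\cN^2$ is within distance $Cm\sigma_0$ of a multiple of $S^2\cN(\ell)$. Take one of the $\cN(\ell)$ as $\cP_0$, and rescale the form so that the first inequality in \eqref{L1} holds. The second then holds for every self-dual $\cE$, by \eqref{sigma0}.

For arbitrary $\ell\ne0$, let $c_i$ be the exponents of $\cN(\ell)$ relative to $\cP_0$, and let $\bar c$ be their mean. We have shown that $\sum_{i\le j}|c_i+c_j+c|\le Cm\sigma_0$ for some $c$. Averaging over $j$, and then over $i$, gives
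\begin{equation}\label{mean}
\sum|c_i-\bar c|\le C\sigma_0.
\end{equation}

To choose $\cE$, take a basis $p_i$ of $\cP_0$. Let $\cE_i\subset\Lambda$ consist of the coefficients of $p_i$ in $\cN\cap\sum_{j\le i}p_j\Lambda$, and let $\gamma_i$ be its index in any self-dual lattice. Then $\sum\gamma_i\le C\sigma_0$ by \eqref{L1}.

Order the monomials $p_ip_j$ lexicographically, with $p_1<\dots<p_m$, and let $t^{u_{ij}}R$ be the graded pieces of $\cN^2$. Then $\sum|u_{ij}|\le Cm\sigma_0$. Taking leading terms of products gives $\cE_i\subset t^{u_{ij}}\cE_j^*$, where $*$ denotes the dual with respect to the form. Hence
\[
\sum_{i,j}\dist(\cE_i,\cE_j^*)\le\sum_{i,j}(\gamma_i+\gamma_j+12|u_{ij}|)\le Cm\sigma_0.
\]
So some $\cE'=\cE_j^*$ satisfies $\sum_i\dist(\cE_i,\cE')\le C\sigma_0$. Averaging the triangle inequality for the chains $\cE',\cE_i,\cE_l^*,\cE'^*$ over $i,l$ gives $\dist(\cE',\cE'^*)\le C\sigma_0/m$.

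Choose a basis of $\cE'$ consisting of three mutually orthogonal pairs, and rescale one vector of each pair. This gives a self-dual lattice $\cE$ with $\dist(\cE,\cE')\le C\sigma_0/m$. For primitive $\ell\in\cE$ we conclude that
\[
m\bar c=[\cP_0:\cN(\ell)]\le\sum_iv\langle\cE_i,\ell\rangle\le\sum_i\dist(\cE_i,\cE)\le C\sigma_0.
\]
Together with \eqref{mean}, this proves \eqref{L2}.
\end{proof}

\section{Construction of a good model}\label{s7}

Return to $A$ and $\cD$. Put $\bar P=P/P_\eta$ and $\bar H=\bar P^\vee\subset\widehat H$. The image $f_\delta$ of $\nabla_\delta\eta$ in $\bar P\otimes\Lambda$ does not depend on the basis of $\Lambda$. By Lemma \ref{jac}, the module
\[
\cN=\{f_\delta:\delta\in\cD\}
\]
is a lattice. With $\eta_\ell=\langle\eta,\ell\rangle$, the lattice $\cN(\ell)$ consists of the classes of the $\nabla_\delta(\eta_\ell)$.

For a weak model, let $\bar\cP$ be the image of $\cP$ in $\bar P$, and put $\bar\cH=\cH\cap\bar H$. Since $\cP$ is preserved by the $\nabla_\delta$, we have $\cN\subset\bar\cP\otimes\cE$. Set
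\[
g_0=[\bar\cP\otimes\cE:\cN].
\]
For a model, $g_0\le g_1$.

Consider the quadratic form $\Psi=Q\circ\eta\in S^2P$. As a linear form on $\Gamma^2\widehat H$, it is the diagonal of $B$:
\begin{equation}\label{diag}
\Psi(\hat\tau)=B(\tau,\tau),\qquad\tau\in\Gamma^2H.
\end{equation}
Indeed, both sides are additive and Frobenius-semilinear, and they agree on the $\xi^{[2]}$. Let $\Sigma=P_\eta P$ be the kernel of $S^2P\to S^2\bar P$. Then $\Psi$ and the $\nabla_\delta\Psi$ lie in $\Sigma$, and
\begin{equation}\label{second}
\nabla_{\delta'}\nabla_\delta\Psi\equiv f_{\delta'}f_\delta\pmod\Sigma.
\end{equation}
Let $\cT$ be the $R$-span of $\Psi$ and the $\nabla_\delta\Psi$, $\delta\in\cD$. The surjection
\begin{equation}\label{tangent}
P\otimes\Lambda\to\Sigma,\qquad f\mapsto\langle\eta,f\rangle,
\end{equation}
sends $\eta$ to 0, sends $\theta_i\eta$ to $\mathrm{tr}(\theta_i)\Psi$, and sends $\nabla_\delta\eta$ to $\nabla_\delta\Psi$ modulo $R\Psi$. Hence $\cT$ is a lattice in $\Sigma$. Put $g'=[S^2\cP\cap\Sigma:\cT]$.

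By Lemma \ref{max}, there is a horizontal lattice $\cL\subset\Gamma^2\widehat H$ which is self-dual for $\widehat B$. Let $\cM=\cL^\vee\subset S^2P$, and let $\bar\cM$ be its image in $S^2\bar P$. By \eqref{diag}, $\Psi\in\cM$. All iterated derivatives of $\Psi$ then lie in $\cM$, so \eqref{second} gives
\[
\cT\subset\cM\cap\Sigma,\qquad\cN^2\subset\bar\cM.
\]
Also $d=[S^2\cP:\cM]$. Additivity of indices now yields
\begin{equation}\label{sigma}
\sigma:=g_0-\frac{6(d-g')}{m+1}
=\sigma_0+\frac6{m+1}\bigl([\bar\cM:\cN^2]+[\cM\cap\Sigma:\cT]\bigr).
\end{equation}
The left expression does not involve $\cL$. The right one does not involve $\cE$ or $\cH$, and is unchanged when $Q$ is rescaled. Thus $\sigma$ is independent of all choices, and all the terms on the right are nonnegative. We shall construct a model with $g_0\le C\sigma$.

For $\ell\in\widehat\Lambda$, write $\widehat A_\ell=\langle\widehat A,\ell\rangle$.

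\begin{lemma}\label{rank}
Let $\cE$ be self-dual. Let $\cP'\subset\bar P$ be a lattice with $\ex(\cP',\cN(\ell))\le y$ for all primitive $\ell\in\cE$, and put $r=\lfloor100y/n\rfloor$. Then, for every primitive $\ell\in\widehat\cE$,
\[
\rho_{2r}(\widehat A_\ell|_{\cP'^\vee})\ge0.9n.
\]
In particular, for a weak model this applies to $\cP'=\bar\cP$ and $y=g_0$.
\end{lemma}

\begin{proof}
Write $\ell=\sum c_i\hat\ell_i$ for a basis $\ell_i$ of $\cE$. We may assume $c_1=1$. There is a $K^2$-linear projection $\pi:K\to K^2$ with $v(\pi c)\ge v(c)$. To obtain it, lift a basis of the residue field over its squares to elements $1=e_1,e_2,\dots$, and use the $R^2$-basis $e_j,te_j$ of $R$.

Put $\ell'=\sum\sqrt{\pi(c_i)}\,\ell_i$, a primitive vector of $\cE$, and let $\phi=\eta_{\ell'}$. Since $\widehat A_\ell(\zeta,\zeta)=\sum c_i\eta_{\ell_i}(\zeta)^2$, applying $\pi$ gives
\begin{equation}\label{phi}
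2v(\phi(\zeta))\ge v(\widehat A_\ell(\zeta,\zeta)),\qquad\zeta\in\widehat H.
\end{equation}

Let $\cD_0\subset\cD$ consist of the derivations killing all $c_i$. Then $\cD$ is generated by $\cD_0$ and at most six more elements. The form $\widehat A_\ell$ is defined over $K^2(c_1,\dots,c_6)$. Over that field, decompose it as an orthogonal sum $X'\oplus X''$ of a nondegenerate diagonal form and an alternating form. The vectors of an adapted basis are killed by $\nabla_\delta$ for $\delta\in\cD_0$.

By \eqref{phi}, $\phi$ vanishes on $X''$, and hence so does $\nabla_\delta\phi$ for $\delta\in\cD_0$. Since $\cN(\ell')$ spans $\bar P$, we have $\dim(X''\cap\bar H)\le6$. Thus $\dim X'\ge n-12$.

Rescale the orthogonal basis of $X'$ so that the diagonal entries have valuation $0$ or $-1$, and let $\cH'$ be its span. By \eqref{phi}, $\phi$ is integral on $\cH'$. So are the $\nabla_\delta\phi$ for $\delta\in\cD_0$, because these derivations are logarithmic. Intersecting $\bar H$ with the kernels of the six remaining derivatives, we obtain a subspace $Y_1\subset\widehat H$ of codimension at most 12 with $\cH'\cap Y_1\subset\cN(\ell')^\vee$.

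Fewer than $n/100$ exponents of $\cN(\ell')$ relative to $\cP'$ exceed $r$. So there is a subspace $Y\subset Y_1$, of codimension at most $n/100$ in $Y_1$, with $t^r(\cH'\cap Y)\subset\cP'^\vee$. On $\cH'\cap Y$ we have
$\rho_0(\widehat A_\ell)\ge n-12-2(12+n/100)\ge0.9n$.
\end{proof}

\begin{lemma}\label{weak}
There is a weak model with $g_0\le C\sigma$.
\end{lemma}

\begin{proof}
Take $Q,\cE,\cP_0$ from Theorem \ref{lattice}, and complete $(Q,\cE)$ to a maximal weak model. Put
\[
\cH_0=\cP_0^\vee\subset\bar H,\qquad\cH^+=\cH+\cH_0,\qquad x=[\cH^+:\cH].
\]
By \eqref{L1}, $g_0\le6x+C\sigma$. So it suffices to show that $x\le C\sigma$. We estimate the poles of $\widehat B$ on $\cH^+\cH^+$, the span of the products $\zeta y$ with $\zeta,y\in\cH^+$.

By \eqref{B}, $\widehat B$ is integral on $\cH\cH$. Adjoining small multiples of the $\hat\xi_i^{[2]}$ and using Lemma \ref{max}, we can choose $\cL\supset\cH\cH$. We have $\cL\cap\Gamma^2\bar H=\bar\cM^\vee$. By \eqref{L1} and \eqref{sigma}, $\dist(\bar\cM,S^2\cP_0)\le Cn\sigma$. So the image of $\cH_0\cH_0$ modulo $\cL$ has length at most $Cn\sigma$.

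By \eqref{L2}, $\ex(\bar\cH,\cH_0)=\ex(\cP_0,\bar\cP)\le C\sigma$. Hence adding $\bar\cH\cH_0$ increases this length by at most $Cn\sigma$. Finally, $\cH$ is generated by $\bar\cH$ and six vectors $\zeta$, and each $\zeta\cH_0$ adds length at most $x$. Therefore
\begin{equation}\label{upper}
\pol(\widehat B|_{\cH^+\cH^+})\le Cn\sigma+12x.
\end{equation}

For the lower bound, put $N=\lfloor n/120\rfloor$ and $X_0=\widehat H$. Inductively choose $\zeta_i,\zeta_i'\in\cH^+\cap X_{i-1}$ such that
\[
\widehat A(\zeta_i,\zeta_i')=t^{-b_i}\ell_i,\qquad\ell_i\in\widehat\cE\text{ primitive},
\]
with $b_i>0$ as large as possible. Let $X_i\subset X_{i-1}$ be the subspace $\widehat A$-orthogonal to $\zeta_i$ and $\zeta_i'$. Its codimension in $\widehat H$ is at most $12i$. Stop after $N$ steps, or earlier if $\widehat A$ becomes integral. Let $X$ be the last subspace.

Let $\beta$ be a coordinate of $\widehat A|_{\cH^+}$ in a basis of $\widehat\cE$. For $j\ge1$, suppose exactly $i$ of the numbers $b_1,b_2,\dots$ are at least $j$. Then $\rho_{-j}(\beta)\le24i$ if $i<N$, and $\rho_{-j}(\beta)\le n\le240i$ if $i=N$. Hence $\pol(\beta)\le240\sum b_i$. By maximality of the weak model, $\widehat A$ embeds $\cH^+/\cH$ in $\mathrm{Hom}(\cH,\widehat\Lambda/\widehat\cE)$. It follows that
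\begin{equation}\label{x}
x\le1440\sum b_i.
\end{equation}

For $y,y'\in\cH_0\cap X$, formula \eqref{B} gives
\[
\widehat B(\zeta_iy,\zeta_j'y')=\delta_{ij}\,t^{-b_i}\widehat A_{\ell_i}(y,y').
\]
Apply Lemma \ref{rank} to $\cP_0$, using \eqref{L2}. As $X$ has codimension at most $n/10$, each $\widehat A_{\ell_i}$ has $\rho_{2r}\ge0.7n$ on $\cH_0\cap X$, where $r\le C\sigma/n$. Consequently
\[
\pol(\widehat B|_{\cH^+\cH^+})\ge0.7n\sum(b_i-2r)\ge0.7n\sum b_i-Cn\sigma.
\]
With \eqref{upper} and \eqref{x}, this gives $x\le C\sigma+Cx/n$. So $x\le C\sigma$.
\end{proof}

\begin{lemma}\label{strong}
There is a maximal model with $g_0\le C\sigma$.
\end{lemma}

\begin{proof}
Start from Lemma \ref{weak}. Choose a symplectic basis $\ell_i,\ell_i^*$, $1\le i\le3$, of $\cE$ such that $Q$ vanishes on the span of the $\ell_i$. The vectors $\ell_i$ and $\ell_i^*+Q(\ell_i^*)\ell_i$ form a hyperbolic basis of a lattice $\cE'$. Let $u\ge0$ be least such that all $t^uQ(\ell_i^*)$ are integral. Then $(Q,\cE',t^u\cH)$ is a model, and its invariant $g_0$ is larger by $6mu$. Making it maximal can only decrease $g_0$. It is thus enough to prove that $u\le200g_0/n$ for the original weak model.

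Suppose $u>0$. On the span of the $\hat\ell_i^*$, the form $\widehat Q$ is the square of a linear form. Change the basis of this span over $R$, and change the $\hat\ell_i$ dually. We obtain a symplectic basis $e_i,e_i^*$ of $\widehat\cE$ on which $\widehat Q$ vanishes, except that $\widehat Q(e_1^*)=\gamma$ with $v(\gamma)=-2u$. Replacing $e_1^*$ by $e_1^*+\gamma e_1$ gives a hyperbolic basis.

In the corresponding basis of $\widehat V$, a multiple of the Frobenius pullback of $\widetilde A$ is a $4\times4$ block matrix with
\[
A_{12}=\widehat A_{e_1^*}+\gamma\widehat A_{e_1},\qquad A_{34}=\widehat A_{e_1},
\]
and with $A_{13},A_{14},A_{23},A_{24}$ integral on $\cH$. Multiply the first two block rows and columns by $t^u$. Modulo $t^u$, only four blocks remain, one in each row and column, and each is a unit multiple of $\widehat A_{e_1}$. Since $\widetilde A$ has rank $2n+2$, we get
\[
4\rho_{u-1}(\widehat A_{e_1}|_\cH)\le2n+2.
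\]
Lemma \ref{rank} now gives $u\le2\lfloor100g_0/n\rfloor$.
\end{proof}

We arrive at the local inequality.

\begin{theorem}\label{local}
There are absolute constants $0<\eps<1/2$ and $C_0>0$ such that $A$ has a model for which either $d=0$, or $g_1\ge1$ and
\begin{equation}\label{key}
\frac{6d}{n+1}\le(1-\eps)(g_1-1)+\frac{C_0}n.
\end{equation}
\end{theorem}

\begin{proof}
Take the model of Lemma \ref{strong}. Let $t^a$ be the largest elementary divisor of the map $\cE\to\cP$, $\ell\mapsto\eta_\ell$. Some primitive $\ell$ has $\eta_\ell\in t^a\cP$. Then $\cN(\ell)\subset t^a\bar\cP$, so $ma\le g_0$.

The map $\cP\otimes\cE\to S^2\cP\cap\Sigma$ given by \eqref{tangent} has cokernel killed by $t^a$, hence of length at most $6na\le12g_0$. It sends the columns of $J_1$ into $\cT$. Therefore $g'\le g_1+12g_0\le13g_1$. Now \eqref{sigma} and $g_0\le C\sigma$ give, for a suitable absolute $\eps>0$,
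\begin{equation}\label{coarse}
\frac{6d}{n+1}\le\frac{6d}{m+1}=g_0-\sigma+\frac{6g'}{m+1}\le(1-2\eps)g_1.
\end{equation}
So $d>0$ implies $g_1\ge1$, and \eqref{key} holds if $g_1\ge1/\eps$.

Assume $1\le g_1<1/\eps$. Then $g_0$ and $g'$ are bounded by absolute constants. Let $\cP_1$ be the largest lattice, and $\cP_2$ the smallest, such that
\[
\cP_1\otimes\cE\subset\cN\subset\cP_2\otimes\cE.
\]
Put $h=[\bar\cP:\cP_2]$. Then $0\le6h\le g_0$ and $[\bar\cP:\cP_1]\le6g_0$. We have $\cP_1\cP_2\subset\cN^2\subset S^2\cP_2$, and $S^2\cP_2/\cP_1\cP_2=S^2(\cP_2/\cP_1)$ has bounded length. Choose $\cL\supset\Gamma^2\cH$. Since $\cT\subset\cM\cap\Sigma$,
\begin{equation}\label{shallow}
d\le g'+[S^2\bar\cP:\bar\cM]\le(m+1)h+C-[\bar\cM:\cN^2].
\end{equation}
If $h=0$, then $d\le C$, and \eqref{key} follows.

If $h>0$, choose a primitive $\zeta\in\bar\cH$ annihilating $\cP_2$ modulo $t$. By maximality, $\ell=\widehat A(\zeta,\zeta')$ is primitive for some $\zeta'\in\cH$. The map
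\[
\bar\cM\to\bar\cP/t\bar\cP,\qquad\varphi\mapsto(y\mapsto\varphi(\zeta y)),
\]
kills $\cN^2$. For $y'\in\cH$, the functional $\widehat B(\cdot,\zeta'y')$ lies in $\cM$. By \eqref{B}, the form $\widehat B(\zeta y,\zeta'y')$ differs from $\widehat A_\ell(y,y')$ by an integral form of rank at most 6. Lemma \ref{rank} applies with $r=0$ and gives $[\bar\cM:\cN^2]\ge0.9n-6$. By \eqref{shallow},
\[
\frac{6d}{n+1}\le6h-5\le g_1-5\le(1-\eps)(g_1-1).\qedhere
\]
\end{proof}

\section{Orders of $j_1$ and $j_2$ at a place}\label{s8}

Let $z$ be a movable point over $K=\kappa(T)$, with a lift to $\cX(K)$. The fibre of $\cA^\circ$ over this lift is a $PGL(H)$-torsor. Scalars in $GL(H)$ act with weight one both on $H$ and on the bundle $(H\otimes U)/\ker\widetilde A$. So the index of the Brauer class of the torsor divides $n$ and $2n+2$. The class is therefore represented by a quaternion algebra $\Delta$, which is split when $n$ is odd.

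Over any finite separable splitting field we obtain a hypermatrix $A$ for which $\Der_k\kappa$ is versal. Fix tuples in $\Der_k\kappa$ with $J_1\ne0$ and $J_2\ne0$. By Lemma \ref{jac}, the elements $j_1,j_2$ of \eqref{j} are Galois invariant, so they belong to $K^*$.

\begin{theorem}\label{place}
Let $v$ be a place of $K/\kappa$. There are a finite separable splitting field $K'$, a place of $K'$ over $v$ with ramification index $e$, and a model of $A$ at that place, such that
\begin{equation}\label{global}
\Bigl(1-\frac\eps2\Bigr)v(j_1)+\frac{C_0}n\,v(j_2)\ge\frac{\eps d}e.
\end{equation}
\end{theorem}

\begin{proof}
For a model over $K'$, the numbers $d,g_i,v_\cH$ refer to the normalized valuation of $K'$. Put $\gamma_i=v_\cH(J_i)/e$, for the fixed tuples of derivations. Then
\[
v(j_1)=(n+1)\gamma_1-6d/e,\qquad v(j_2)=(n+1)\gamma_2-10d/e.
\]
Since $3\eps-10C_0/n\ge\eps$, it suffices to prove that
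\begin{equation}\label{target}
\frac{6d}{e(n+1)}\le\Bigl(1-\frac\eps2\Bigr)\gamma_1+\frac{C_0}n\gamma_2.
\end{equation}
Let $R$ be the valuation ring of $v$. It is preserved by $R\cdot\Der_k\kappa$. We shall use a submodule of $R\cdot\Der_k\kappa$ of finite colength $c$ whose elements are logarithmic on $K'$, and apply Theorem \ref{local} to its span over the valuation ring of $K'$. As the Jacobians are alternating and multilinear in the derivations,
\begin{equation}\label{loss}
\gamma_i\ge g_i/e-c.
\end{equation}

\emph{Case 1: $\Delta$ is split, or contains an element $y$ of reduced trace 1 and integral reduced norm.} Take $K'=K$ or $K'=K(y)$, respectively. This extension is \'etale at $v$, so $e=1$. The derivations with $\delta t\in tR$ form a submodule of colength $c\le1$.

If $d=0$, Lemma \ref{gain} gives $\gamma_1,\gamma_2\ge0$. If $d>0$, then $\gamma_1\ge g_1-1\ge0$. Also $\gamma_2\ge1$, by Lemma \ref{gain}(ii) for an unmixed model, and by Lemma \ref{gain}(i) and \eqref{loss} for a mixed one. So \eqref{target} follows from \eqref{key}.

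\emph{Case 2: there is no such element, and $\Delta$ is a division algebra.} Choose $y\in\Delta$ of reduced trace 1, with reduced norm $a$, so that $s=-v(a)>0$ is minimal. This is a standard measure of wild ramification; cf.~\cite{Ti}. Put $K'=K(y)$, so that $y^2+y=a$. Extend $v$ to $K'$ without renormalizing it, and denote conjugation by a bar.

Minimality, applied to $y+w$ with $w\in K$, gives $v(y+w)\le v(y)=-s/2$. Hence $v(w_0+w_1y)=\min(v(w_0),v(w_1y))$ for $w_0,w_1\in K$, and
\begin{equation}\label{conj}
v(w+\bar w)\ge v(w)+s/2,\qquad w\in K'.
\end{equation}
Since $\delta y=\delta a$, the derivations with $\delta t\in tR$ and $\delta a\in R$ are logarithmic on $K'$. They form a submodule $\cD_K$ of colength $c\le1+s\le2s$. We claim that every model satisfies
\begin{equation}\label{wild}
g_0\ge ens/10.
\end{equation}
Granting this, \eqref{loss} gives $\gamma_1\ge(1-20/n)g_1/e$ and $\gamma_2\ge-20g_1/(en)$. Theorem \ref{local} gives $6d/(n+1)\le(1-\eps)g_1$. For large $n$ these imply \eqref{target}.

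To prove \eqref{wild}, use the descent of the class of $A$ to $K$. It gives a conjugate-linear bijection $\iota$ of $H_{K'}$ with $\iota^2=b\in K^*$ and
\[
A(\iota\xi,\iota\xi')=\mu\,\overline{A(\xi,\xi')},\qquad\mu\bar\mu=b^2.
\]
By Hilbert's Theorem 90 we can rescale $A$ so that $\mu=b$. The algebra $K'\oplus K'\iota$ is isomorphic to $\Delta$. We have
\begin{equation}\label{nonsquare}
v(b+w^2)\le v(b)\quad\text{for all }w\in K'.
\end{equation}
Otherwise $y+(y/w)\iota$ would have trace 1 and norm $a(1+b/(w\bar w))$. By \eqref{conj} this norm would have valuation greater than $-s$, contrary to the choice of $y$.

Take a basis $c_i\hat\xi_i$ of $\cH$, and retain $n'\ge n/2$ indices for which the $c_i$ are equal. For these indices put
\[
\zeta_i=c_i\bigl(\hat\xi_i+b^{-1}\widehat{\iota\xi_i}\bigr).
\]
Their coordinate matrix has an $n'\times n'$ submatrix $M=1+b^{-1}M'$, with the entries of $M'$ in $K'^2$. We assert that $\rho_0(M)\ge n'/2$. If not, the Smith normal form over the quadratic extension $K'^2(b)$ of $K'^2$ gives a subspace of codimension less than $n'/2$ on which $M$ strictly increases valuations. This subspace contains a nonzero vector with entries in $K'^2$. But \eqref{nonsquare} shows that $M$ cannot increase the valuation of such a vector. Thus the module spanned by the $\zeta_i$ contains a direct summand of $\cH$ of rank at least $n/4$.

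Let $\phi\in P$ be a coordinate of $\eta$ in the original $K$-basis of $\Lambda$. Choose $\gamma\in K'^*$ such that $\gamma\phi=\eta_\ell$ with $\ell\in\cE$ primitive. The elements $\gamma\nabla_\delta\phi$, $\delta\in\cD_K$, lie in $\cP$, and their classes generate $\cN(\ell)$. If $\delta b=0$, then $\psi=\nabla_\delta\phi$ satisfies
$\psi(\widehat{\iota\xi})=b\,\overline{\psi(\hat\xi)}$.
By \eqref{conj}, it follows that $v(\gamma\psi(\zeta_i))\ge s/2$.

The module $\cD_K$ is generated by the derivations killing $b$ and at most one more element. Intersect the above direct summand with $\bar H$ and with the kernel of the remaining derivative of $\phi$. We obtain a direct summand of $\bar\cH$, of rank at least $n/4-7$, on which all values of $\cN(\ell)$ have valuation at least $s/2$. Hence
\[
g_0\ge[\bar\cP:\cN(\ell)]\ge e(n/4-7)s/2\ge ens/10.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{s9}

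\begin{theorem}\label{main}
There is an integer $n_0$ such that the following holds for every $n\ge n_0$, over every algebraically closed field of characteristic 0. Let $X$ be the instanton component $I_n$ or the variety $\widetilde I_n$ of its monad data.

(i) $X$ is not retract rational. In particular, it is neither stably rational nor rational.

(ii) Every dominant generically finite rational map from a projective space to $X$ has even degree.
\end{theorem}

\begin{proof}
If (i) or (ii) fails, Theorem \ref{spec} gives a movable point $z\in\cZ(\kappa(T))$ which is not in $\cZ(\kappa)$. Multiply \eqref{global} by $\deg v$ and sum over all places of $\kappa(T)/\kappa$. The left sides add up to zero by the product formula. The right sides are nonnegative. Hence every place has a model with $d=0$.

By Lemma \ref{gain} such a model is not mixed. It is therefore a point of $\cA$ over the valuation ring of $K'$, lying over $z$. So every function in $\cO(\cA_O)^G$ takes at $z$ a value without poles, that is, a value in $\kappa$. Since $\cZ$ is open in $\Spec\cO(\cA_O)^G$, we get $z\in\cZ(\kappa)$, a contradiction.
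\end{proof}

\begin{corollary}
For every $n\ge n_0$, the space $M(0,n)$ has a generically smooth component of the expected dimension $8n-3$ which is not stably rational.
\end{corollary}

\begin{remark}
The constants in the proof are effective, but we have not computed $n_0$, and the value they give is very large. The count in Step 1 of Section \ref{s4} suggests that the true threshold is close to 10. We do not prove this.
\end{remark}

\begin{remark}
The argument detects only families of rational curves whose reduction modulo 2 is separable. It does not decide whether $I_n$ is unirational for large $n$.
\end{remark}

\end{document}
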